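\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=30mm]{geometry}
\usepackage{hyperref}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Definition}{Definition}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}\ }
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[Variational wave equations through the axis]{Global conservative solutions through the axis for two-dimensional variational wave equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the radial variational wave equation in the plane and the quasilinear equivariant $O(3)$ $\sigma$-model, which describes a nematic director field with unequal elastic constants. For the first equation, every finite energy datum is shown to have a global weak solution which conserves energy, including across the axis. For the second, we construct a global weak solution which is conservative except at finitely many times. At each of these times at least the energy of one static bubble is lost at the axis, and in degree zero there is no loss below twice that energy. Global existence requires neither small data nor a monotone wave speed. The main step is to prove that focusing at the axis creates no oscillations.
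\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $r=|x|$ with $x\in\R^2$, let $k\ge0$ be an integer, and consider the variational principle
\begin{equation}\label{action}
\delta\iint\Big(u_t^2-c^2(u)u_r^2-\frac{g^2(u)}{r^2}\Big)r\,dr\,dt=0,\qquad g(u)=k\,c(0)\sin u .
\end{equation}
Its Euler--Lagrange equation is
\begin{equation}\label{eq}
u_{tt}-c(u)\big(c(u)u_r\big)_r-\frac{c^2(u)}{r}u_r+\frac{g(u)g'(u)}{r^2}=0 .
\end{equation}
We prescribe data $(u,u_t)|_{t=0}=(u_0,u_1)$, with $u_0\in H^1_{loc}(0,\infty)$ and finite energy
\begin{equation}\label{data}
E_0=\mathcal E(u_0,u_1):=\frac12\int_0^\infty\Big(u_1^2+c^2(u_0)u_{0,r}^2+\frac{g^2(u_0)}{r^2}\Big)r\,dr<\infty .
\end{equation}
The wave speed is a smooth function such that
\begin{equation}\label{con}
0<c_0\le c\le1,\qquad \sup|c'|<\infty,\qquad c\text{ is $\pi$-periodic if }k\ge1 .
\end{equation}
The upper bound $1$ only fixes the unit of time. When $k\ge1$, finite energy implies that the limits $u_0(0)$ and $u_0(\infty)$ exist and belong to $\pi\mathbb Z$.

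Solutions of \eqref{eq} can break down in two ways. The dependence of $c$ on $u$ causes gradient blowup away from the axis $r=0$ \cite{GHZ,HW}. In addition, the energy is invariant under $(t,r)\mapsto(\lambda t,\lambda r)$ and can concentrate on the axis \cite{RR,RS}. We construct solutions which continue past both kinds of singularity.

\subsection{Physical background}
\mbox{}

\step{Radial variational wave equation.}
For $k=0$, \eqref{eq} is the radial form of
\begin{equation}\label{vwe}
u_{tt}-c(u)\nabla\cdot\big(c(u)\nabla u\big)=0,\qquad x\in\R^2 .
\end{equation}
This is the two-dimensional version of the equation for planar orientation waves in a nematic liquid crystal; see \cite{BZ,GHZ,HW}.

\step{Quasilinear $O(3)$ $\sigma$-model.}
A director field $\mathbf n\in\mathbb S^2$ with rotational inertia has the Lagrangian $|\mathbf n_t|^2-W$, where
\[
W=K_1(\nabla\cdot\mathbf n)^2+K_2(\mathbf n\cdot\nabla\times\mathbf n)^2+K_3|\mathbf n\times(\nabla\times\mathbf n)|^2
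\]
is the Oseen--Frank energy \cite{AH}. For $\mathbf n=(\sin u\cos\vartheta,\sin u\sin\vartheta,\cos u)$, with $\vartheta$ the polar angle, the action reduces up to a null Lagrangian to \eqref{action} with
\[
k=1,\qquad c^2(u)=K_1\cos^2u+K_3\sin^2u .
\]
The resulting equation is also the wave part of the Ericksen--Leslie system for Poiseuille flow in a tube \cite{CCS}. For constant $c$ and $k\ge1$, \eqref{eq} is the $k$-equivariant wave map equation into the sphere.

Cai, Chen and Shen \cite{CCS} present their one-dimensional theory as a preparation for such symmetric problems in several dimensions. For the tube, they anticipate results outside a small cylinder around the axis. Here the axis is included.

\subsection{Main results of this paper}
\begin{Definition}[Weak solution]\label{def_weak}
A function $u$ on $[0,\infty)\times(0,\infty)$ is a {\bf weak solution} of \eqref{eq}--\eqref{data} if the following hold.
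\begin{itemize}
\item[(i)] The function $u$ is locally H\"older continuous with exponent $1/2$, and $\mathcal E(u,u_t)$ is bounded in time. The map $t\mapsto(u_t,u_r)$ is weakly continuous in $L^2(r\,dr)$, and the initial data are attained.
\item[(ii)] For every $\varphi\in C^1_c((0,\infty)\times[0,\infty))$, with $\varphi(t,0)=0$ if $k\ge1$,
\begin{equation}\label{weak}
\iint\Big[u_t\varphi_t-c^2u_r\varphi_r-\Big(cc'u_r^2+\frac{gg'}{r^2}\Big)\varphi\Big]r\,dr\,dt=0 .
\end{equation}
\end{itemize}
\end{Definition}

For $k=0$, averaging test functions over rotations shows that $u$ solves \eqref{vwe} in distributions on the whole plane. As in one dimension, the energy of a conservative solution is described by a measure $\mu^t$; see Definition \ref{def_con}.

\begin{Theorem}[Radial equation]\label{thm0}
Let $k=0$ and assume \eqref{con}. For all data satisfying \eqref{data}, there is a global weak solution which is conservative across the axis on $[0,\infty)$, with energy $E_0$. Moreover, there are $\alpha>0$ and $C$, depending only on $E_0$ and the equation, such that
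\begin{equation}\label{decay}
\frac1T\int_0^T\mu^t([0,\ell])\,dt\le C\Big(\frac{\ell}{T}\Big)^{\alpha}\qquad\text{for all }\ell,T>0 .
\end{equation}
\end{Theorem}

For $k\ge1$ there are static solutions going from $0$ to $\pi$, the \emph{bubbles}, given by $rc(u)u_r=g(u)$. Their energy is
\[
E_*:=\Gamma(\pi),\qquad\text{where }\ \Gamma(u):=\int_0^uc(s)g(s)\,ds .
\]
The function $\Gamma$ is nonnegative and $2\pi$-periodic, and equals $E_*$ only at odd multiples of $\pi$.

\begin{Theorem}[Equivariant equation]\label{thm1}
Let $k\ge1$ and assume \eqref{con}. For all data satisfying \eqref{data}, there is a global weak solution, conservative away from the axis, with the following properties.
\begin{itemize}
\item[(i)] There are times $0=T_0<T_1<\dots<T_N<T_{N+1}=\infty$ such that the solution is conservative across the axis on each $[T_i,T_{i+1})$, with energy $E_i$, and
\[
E_{i+1}\le E_i-E_*\qquad(0\le i<N).
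\]
In particular $N\le E_0/E_*$.
\item[(ii)] If $u_0(0)=u_0(\infty)$ and $E_0<2E_*$, then $N=0$ and \eqref{decay} holds.
\end{itemize}
\end{Theorem}

For constant $c$ and $k=1$, the number $2E_*$ is the sharp threshold for blowup in degree zero \cite{CKLS}. To our knowledge, Theorems \ref{thm0} and \ref{thm1} are the first large data global existence results for \eqref{eq} with nonconstant $c$ on a domain containing the axis. We do not address uniqueness, dimension three, or the coupling with the fluid velocity.

Section \ref{sec_prev} reviews earlier work and defines conservative solutions. Section \ref{sec_ideas} explains the method. Sections \ref{sec_app} to \ref{sec_emit} contain the construction, and Section \ref{sec_end} completes the proofs.

\section{Previous results and conservative solutions}\label{sec_prev}
In one dimension, Zhang and Zheng \cite{ZZ03,ZZ05} constructed weak solutions for monotone $c$. Conservative solutions for general $c$ were constructed by Bressan and Zheng \cite{BZ}; see also \cite{HR}. Uniqueness was proved in \cite{BCZ} and Lipschitz dependence in \cite{BC}. The corresponding results for a general scalar variational equation are in \cite{H,CCDS,CCS}.

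In several dimensions, Hu and Wang \cite{HW} proved that smooth radial solutions of the variational wave equation can break down even for small energy. For constant $c$, global weak wave maps into spheres go back to Shatah \cite{Sh}, and Struwe \cite{St03} showed that equivariant blowup produces a bubble. Chen, Huang, Xu and Zhang \cite{CHXZ} obtained global weak solutions of the tube flow in the one-constant case. In these last three works the wave equation is semilinear.

We use the weighted Riemann variables
\begin{equation}\label{RS}
R=\sqrt r\,(u_t+cu_r),\qquad S=\sqrt r\,(u_t-cu_r),
\end{equation}
which describe incoming and outgoing waves respectively, and we write
\[
a=\frac{c'}{4c\sqrt r},\qquad h_-=\frac{cS}{2r}+\frac{gg'}{r^{3/2}},\qquad h_+=-\frac{cR}{2r}+\frac{gg'}{r^{3/2}} .
\]
The first half of the next definition follows \cite{BCZ}.

\begin{Definition}\label{def_con}
A weak solution is {\bf conservative away from the axis} if there are finite positive measures $\mu_\pm^t$ on $(0,\infty)$, continuous in $t$ when tested against $C_c(0,\infty)$, such that:
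\begin{itemize}
\item[(i)] For every $t$, the absolutely continuous parts of $\mu_-^t$ and $\mu_+^t$ have densities $R^2$ and $S^2$. The singular parts vanish at $t=0$, and for a.e.\ $t$ they are concentrated on $\{c'(u)=0\}$.
\item[(ii)] In distributions on $r>0$,
\[
\begin{cases}
\partial_t\mu_--\partial_r(c\mu_-)=2a(R^2S-RS^2)-2h_-R,\\
\partial_t\mu_++\partial_r(c\mu_+)=-2a(R^2S-RS^2)-2h_+S .
\end{cases}
\]
\end{itemize}
It is {\bf conservative across the axis} on a time interval $I$, with energy $E$, if in addition there is a function $M\ge0$, vanishing outside a countable set, such that
\begin{equation}\label{mu}
\mu^t:=\frac14(\mu_-^t+\mu_+^t)+\frac{g^2}{2r}\,dr+M(t)\delta_0
\end{equation}
is weakly continuous, has mass $E$ for every $t\in I$, and satisfies
\[
\partial_t\mu+\partial_r\Big[\frac c4(\mu_+-\mu_-)\Big]=0
\]
in distributions on the interior of $I\times\R$. All measures are extended by zero.
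\end{Definition}

We shall use the following consequence of Murat's lemma and the div--curl lemma of Murat and Tartar; see \cite{Ev}.

\begin{Lemma}\label{divcurl}
On an open subset of the $(t,r)$ plane, let $X_n\wto X$ and $Y_n\wto Y$ weakly-$*$ in $L^\infty$, and let continuous functions $c_n$ converge locally uniformly to $c>0$. If $\partial_tX_n-\partial_r(c_nX_n)$ and $\partial_tY_n+\partial_r(c_nY_n)$ are bounded in $L^1_{loc}$, then $X_nY_n\wto XY$.
\end{Lemma}

\section{Main ideas}\label{sec_ideas}
\subsection{Why is the axis an obstruction?}
It is natural to solve the problem on $r>\eps$ and let $\eps\to0$. The term $cc'u_r^2$ in \eqref{weak} is not a null form, so it is not weakly continuous. In one dimension every characteristic starts on the initial line, and compactness is inherited from the data. Here outgoing characteristics also start on the axis. If focusing transferred energy to frequencies tending to infinity as $\eps\to0$, the reflected waves would carry these oscillations to distances of order one. The limit would then solve an equation with an additional source.

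\subsection{How are these oscillations excluded?}
There are four steps.
\begin{itemize}
\item[1.] We construct classical approximate solutions from a radial version of the regularized system of Grunert and Reigstad \cite{GR} (Section \ref{sec_app}).
\item[2.] We show that the square roots of the oscillation defects, suitably weighted, satisfy conservation laws. The incoming defect vanishes. The outgoing defect is determined by a measure $j$ on the time axis, its rate of emission (Section \ref{sec_comp}).
\item[3.] We prove a Morawetz estimate for large energy. It implies that the axis carries energy at only countably many times, and that the energy near the axis decays like a power at $j$-almost every time (Section \ref{sec_mor}).
\item[4.] At such a time, the nonlinear terms are integrable along incoming characteristics. The incoming wave therefore reaches the axis without new oscillations. After rescaling, we obtain a linear wave which emits energy but receives none. This is impossible, so $j=0$ (Section \ref{sec_emit}).
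\end{itemize}

Several tools come from earlier work. Higher integrability where $c'\ne0$, and the use of compensated compactness for this equation, are due to Zhang and Zheng \cite{ZZ03,ZZ05}. The commutator argument in Section \ref{sec_comp} is a variant of that of DiPerna and Lions \cite{DL}. Virial multipliers and the Bogomolny factorization are standard for equivariant wave maps \cite{STZ,RS}. Rescaling combined with a Liouville theorem is a classical method; see for instance \cite{Si}. Restarting after a concentration of energy follows Struwe \cite{St85}.

\section{Smooth approximate solutions}\label{sec_app}
Introduce two additional unknowns $\rho,\sigma>0$, and set
\[
P=R^2+c\rho^2,\qquad Q=S^2+c\sigma^2 .
\]
On $\eps\le r\le1/\eps$ we consider the system
\begin{equation}\label{app}
\begin{cases}
u_t=(R+S)/(2\sqrt r),\\
R_t-cR_r=a(2R^2-P-Q)-h_-,\qquad &\rho_t-c\rho_r=2a(R-S)\rho,\\
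S_t+cS_r=a(2S^2-P-Q)-h_+,&\sigma_t+c\sigma_r=-2a(R-S)\sigma,
\end{cases}
\end{equation}
with boundary conditions
\begin{equation}\label{bc}
S=R-2g/\sqrt r,\quad\sigma=\rho\quad\text{at }r=\eps;\qquad R=S,\quad\rho=\sigma\quad\text{at }r=1/\eps .
\end{equation}
The initial data are smooth and satisfy $\rho,\sigma>0$ and $R-S=2\sqrt r\,cu_r$. Near each endpoint we require that $u$ is constant, $g(u)=R=S=0$, and $\rho=\sigma=\eps$. The compatibility conditions for a $C^1$ solution then hold.

The function $Z=2\sqrt r\,cu_r-(R-S)$ satisfies $Z_t=c'u_tZ/c$, so it remains zero. Hence \eqref{RS} holds, $u\in C^2$, and the first condition in \eqref{bc} reads $rcu_r=g$. It follows that
\begin{equation}\label{cr}
c_r=2a(R-S),\qquad \rho_t-(c\rho)_r=0,\qquad\sigma_t+(c\sigma)_r=0 .
\end{equation}
Using also $c_t=2ac(R+S)$, we obtain
\begin{equation}\label{bal}
\begin{cases}
R_t-(cR)_r=-a(P+Q-2RS)-h_-,\\
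S_t+(cS)_r=-a(P+Q-2RS)-h_+,\\
P_t-(cP)_r=2a(SP-RQ)-2h_-R,\\
Q_t+(cQ)_r=-2a(SP-RQ)-2h_+S .
\end{cases}
\end{equation}
The sum of the first two equations is equivalent to
\begin{equation}\label{wave}
(ru_t)_t-(rc^2u_r)_r+\frac{gg'}r=-c'\Big(rcu_r^2+\frac{\rho^2+\sigma^2}4\Big).
\end{equation}
The last two give the energy and momentum identities
\begin{gather}
e_t+\Big(\frac c4(Q-P)\Big)_r=0,\qquad e:=\frac{P+Q}4+\frac{g^2}{2r},\label{en}\\
\Big(\frac{Q-P}{4c}\Big)_t+\Big(\frac{P+Q}4-\frac{g^2}{2r}\Big)_r=\frac{RS}{2r}+\frac{g^2}{2r^2}.\label{mom}
\end{gather}

At $r=\eps$ the energy flux is $-rc^2u_tu_r=-\Gamma(u)_t$. We therefore define the energy measure of an approximate solution by
\[
\mu^t=e\,dr+\Gamma(u(t,\eps))\,\delta_\eps ,
\]
where $\Gamma=0$ if $k=0$. This measure satisfies \eqref{en} on the whole line, with a flux bounded by $e$. Its mass is constant, and for every closed interval $B$,
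\begin{equation}\label{speed}
\mu^t(B)\le\mu^s\big(\{r:\operatorname{dist}(r,B)\le|t-s|\}\big).
\end{equation}
Put $\Psi(t,r)=\mu^t([0,r])$. Since $|\Gamma(u)_r|\le e$, we have
\begin{equation}\label{Gam}
\Gamma(u(t,r))\le\Psi(t,r).
\end{equation}
By \eqref{en},
\begin{equation}\label{flux}
\Psi_t-c\Psi_r=-\frac c2\Big(Q+\frac{g^2}r\Big),\qquad\Psi_t+c\Psi_r=\frac c2\Big(P+\frac{g^2}r\Big).
\end{equation}
Finally, suppose that $\int_\ell^{2\ell}e\,dr\le E$ on a time interval $I$ with $|I|\le\ell$. Comparing $u$ with its averages over radial intervals of length $|t-t'|$ gives
\begin{equation}\label{hol}
|u(t,r)-u(t',r')|^2\le CE\,\frac{|t-t'|+|r-r'|}{\ell}\qquad\text{on }I\times[\ell,2\ell].
\end{equation}

\begin{Lemma}\label{lem_app}
Problem \eqref{app}--\eqref{bc} has a $C^1$ solution for all $t\ge0$.
\end{Lemma}
\begin{proof}
The method of characteristics gives a local $C^1$ solution, which continues as long as its $C^1$ norm is bounded \cite{LY}. The functions $\rho$ and $\sigma$ remain positive. In this proof, constants may depend on $\eps$.

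Set $q_-=(1+P)/\rho$ and $q_+=(1+Q)/\sigma$. By \eqref{cr} and \eqref{bal},
\[
|(\partial_t-c\partial_r)\log q_-|\le C(1+Q),\qquad|(\partial_t+c\partial_r)\log q_+|\le C(1+P).
\]
By \eqref{flux}, the right-hand sides have bounded integrals along the respective characteristics. At the endpoints, $q_-$ and $q_+$ are comparable by \eqref{bc}. A characteristic is reflected a bounded number of times in bounded time, so $q_\pm$ are bounded on bounded time intervals.

Since $\sqrt{1+P}\le Cq_-$ and $\sqrt{1+Q}\le Cq_+$, all the unknowns are bounded, together with $u_t$ and $u_r$. The $r$-derivatives of $R,S,\rho,\sigma$ then solve a linear diagonal system with linear boundary conditions and bounded coefficients. Hence they remain bounded too.
\end{proof}

\section{Compactness away from the axis}\label{sec_comp}
In order to restart the solution later, we allow the data to include finite measures $\mu^0_\pm$ on $(0,\infty)$, with absolutely continuous parts $R^2(0)\,dr$ and $S^2(0)\,dr$ and arbitrary singular parts. Define $\mu^0$ by \eqref{mu} with $M(0)=0$, and let $E_0$ be its mass. If $k\ge1$, we subtract a multiple of $\pi$ so that $u_0(0)=0$.

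By cutting off and mollifying, approximate $(u_0,u_1)$ in energy by smooth data which are constant near $r=0$ and $r=\infty$, with zero velocity there. If $k\ge1$, the two constants are $0$ and $u_0(\infty)$. Choose $\eps_n\to0$ fast enough, and choose $\rho_n(0),\sigma_n(0)$ so that $c\rho_n^2\,dr$ and $c\sigma_n^2\,dr$ converge weakly, with their masses, to the singular parts of $\mu_-^0$ and $\mu_+^0$. Lemma \ref{lem_app} gives solutions indexed by $n$, with $\mu_n^0\wto\mu^0$ and energies tending to $E_0$. We pass to subsequences without relabeling.

\subsection{Weak limits}
\begin{Proposition}\label{prop_lim}
The functions $u_n$ converge locally uniformly in $r>0$ to a function $u$. For every $t\ge0$, there are weak limits
\[
(R_n,S_n)(t)\wto(R,S)(t),\qquad P_n(t)\,dr\wto\mu_-^t,\qquad Q_n(t)\,dr\wto\mu_+^t\qquad\text{on }(0,\infty),
\]
and $\mu_n^t\wto\mu^t$ on $[0,\infty)$. These limits are weakly continuous in $t$.

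Let $P,Q$ be the densities of the absolutely continuous parts of $\mu^t_-,\mu_+^t$. For a.e.\ $t$, the singular parts are concentrated on $\{c'(u)=0\}$. The system \eqref{bal} holds in $r>0$, with $\mu_-,\mu_+$ in place of $P,Q$ on its left-hand side.
\end{Proposition}
\begin{proof}
The convergence of $u_n$ follows from \eqref{hol}, and that of $\mu_n^t$ from \eqref{en}. Fix $T$ and $0\le\chi\in C_c^\infty(0,\infty)$. We omit $n$ in the first two steps.

\step{1.} Multiply \eqref{mom} by $\chi\Psi$. Since $\Psi_r=e$ and $\Psi_t=\frac c4(P-Q)$,
\[
\frac d{dt}\int\chi\Psi\frac{Q-P}{4c}\,dr=\int\chi\,\frac{(P+Q)^2-(P-Q)^2}{16}\,dr+O(1).
\]
Hence $\int_0^T\!\int\chi PQ\le C$.

\step{2.} Let $\beta=R(1+P)^{1/4}$. From \eqref{cr} and \eqref{bal},
\begin{equation}\label{Pdot}
P_t-cP_r=2aR(P-Q)-2h_-R,
\end{equation}
and therefore
\[
\beta_t-(c\beta)_r=-aP(1+P)^{1/4}\Big(1-\frac{R^2}{2(1+P)}\Big)+O\big((1+P)(1+Q)\big).
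\]
Multiply by $\chi c'(u)$, and use $(\partial_t-c\partial_r)u=S/\sqrt r$ and Step 1. We get $\int_0^T\!\int\chi a^2P^{5/4}\le C$. The same bound holds for $Q$.

\step{3.} Considering separately the regions where $|a_n|$ is above and below a small number, we see that $a_nP_n$ and $a_nQ_n$ are locally equi-integrable. So are $a_nS_nP_n$ and $a_nR_nQ_n$, because $|aSP|\le(PQ)^{1/2}(a^2P)^{1/2}$. Also $R_nS_n$ is bounded in $L^2_{loc}$. Thus all right-hand sides in \eqref{bal} are locally equi-integrable, which gives convergence at every time and weak continuity. The limits $a\mu_\pm^t\,dt$ are absolutely continuous. This proves the assertion on singular parts, and shows that $a_nP_n\wto aP$ and $a_nQ_n\wto aQ$.

\step{4.} Let $\zeta\in C_c^\infty(\R)$ equal $1$ near $0$. Apply Lemma \ref{divcurl} to
\[
X_n=P_n\zeta(P_n/m),\qquad Y_n=S_n\zeta(Q_n/m).
\]
For fixed $m$ its hypotheses hold, by \eqref{app}, \eqref{cr}, \eqref{Pdot} and the analogous equation for $Q$. As $m\to\infty$, the functions $a_nX_n$, $Y_n$ and $a_nX_nY_n$ tend to $a_nP_n$, $S_n$ and $a_nS_nP_n$ in $L^1_{loc}$, uniformly in $n$, by equi-integrability. Hence $a_nS_nP_n\wto aSP$. In the same way, $a_nR_nQ_n\wto aRQ$ and $R_nS_n\wto RS$.
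\end{proof}

The limit satisfies \eqref{RS} and \eqref{speed}. The measure $\mu^t$ has mass $E_0$, and has the form \eqref{mu} with $M(t)=\mu^t(\{0\})$.

\subsection{Transport of the defects}
Since $P\ge R^2$ and $Q\ge S^2$, we can define, for every $t$,
\[
\rho=\sqrt{(P-R^2)/c},\qquad\sigma=\sqrt{(Q-S^2)/c}.
\]
These functions measure the oscillation defects. They are not defined as the weak limits of $\rho_n,\sigma_n$. They vanish at $t=0$ and are bounded in $L^2(dr)$.

\begin{Proposition}\label{prop_def}
We have $\rho(t)=0$ for every $t$. There is a nonatomic positive Radon measure $j$ on $[0,\infty)$ such that $\int_0^\infty\sigma(t,r)\,dr=j([0,t])$, and
\begin{equation}\label{jbound}
j([s,t])^2\le C(t-s)\,\mu^t([0,t-s])\qquad(0\le s<t).
\end{equation}
\end{Proposition}
\begin{proof}
We first show that $\rho$ and $\sigma$ satisfy the conservation laws in \eqref{cr} on $r>0$, in integral form between any two times.

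\step{1. Regularization.} The claim is local. We multiply $R$ by a radial cutoff and $\mu_-$ by its square, and modify $c$ outside the support of the cutoff. We may thus assume that $c_r\in L^\infty_tL^2_r(\R)$ and
\[
R_t-(cR)_r=F,\qquad\partial_t\mu_--\partial_r(c\mu_-)=G,\qquad F,G\in L^1([0,T]\times\R).
\]
Let $p(x)=1/(\pi(1+x^2))$ and $p_\kappa(x)=\kappa^{-1}p(x/\kappa)$. Denote by $R_\kappa,P_\kappa,F_\kappa,G_\kappa$ the convolutions of $R,\mu_-,F,G$ with $p_\kappa$ in $r$. Then $R_\kappa^2\le P_\kappa$ and
\[
(\partial_t-c\partial_r)R_\kappa=F_\kappa+\mathcal T_\kappa R,\qquad(\partial_t-c\partial_r)P_\kappa=G_\kappa+\mathcal T_\kappa\mu_-,
\]
where
\[
\mathcal T_\kappa\nu(r)=\int p_\kappa'(r-y)\big(c(y)-c(r)\big)\,d\nu(y).
\]
The kernel satisfies $0\le-xp'(x)\le2p(x)$ and $\int-xp'(x)\,dx=1$. Also $|c(y)-c(r)|\le|y-r|c^\sharp(r)$, where $c^\sharp\in L_t^\infty L_r^2$ is the maximal function of $c_r$. Therefore
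\[
|\mathcal T_\kappa R|\le2c^\sharp\sqrt{P_\kappa},\qquad|\mathcal T_\kappa\mu_-|\le2c^\sharp P_\kappa .
\]
By Lebesgue differentiation, as $\kappa\to0$ we have almost everywhere
\[
R_\kappa\to R,\qquad P_\kappa\to P,\qquad\mathcal T_\kappa R\to c_rR,\qquad\mathcal T_\kappa\mu_-\to c_rP .
\]

\step{2. The chain rule.} For $0<\delta<1$, let $H(R,P)=\sqrt{\delta+(1+\delta)P-R^2}$. On $\{R^2\le P\}$ we have $H^2\ge\delta(1+P)$. Thus $H_R$ and $H_P$ are bounded, and at $(R_\kappa,P_\kappa)$,
\[
|H_R\mathcal T_\kappa R|+|H_P\mathcal T_\kappa\mu_-|+|c_rH|\le C_\delta\,c^\sharp\sqrt{1+P_\kappa}.
\]
The right-hand side is locally equi-integrable, since $c^\sharp$ is a fixed $L^2$ function and $\sqrt{P_\kappa}$ is bounded in $L^2$. Likewise, $H(R_\kappa,P_\kappa)\to H(R,P)$ in $L^1_{loc}$ at each fixed time. Vitali's theorem gives
\[
H_t-(cH)_r=H_R(F+c_rR)+H_P(G+c_rP)-c_rH
\]
in integral form between any two times.

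Where the cutoff equals one, $F+c_rR$ is the right-hand side of the equation for $R$ in \eqref{app}, and $G+c_rP$ is that of \eqref{Pdot}. Substituting, we find
\[
H_t-(cH)_r=2aSH-\frac{\delta R}{H}\big(a(2+P+Q)+h_-\big).
\]
Since $\delta|R|/H\le\sqrt\delta$, the last term disappears as $\delta\to0$, while $H\to\sqrt c\,\rho$ in $L^2_{loc}$. The function $c^{-1/2}$ is continuous, belongs to $H^1_{loc}$, and satisfies $(\partial_t-c\partial_r)c^{-1/2}=-2aSc^{-1/2}$. Multiplying by it gives $\rho_t-(c\rho)_r=0$. The proof for $\sigma$ is symmetric.

\step{3. Consequences.} Let $\varphi_1$ be an increasing cutoff vanishing near $(-\infty,0]$, and let $\varphi_2$ be a decreasing cutoff vanishing near $+\infty$. Testing with $\varphi_1(r)\varphi_2(r+t)$ shows that $\int\rho\,\varphi_1\varphi_2\,dr$ is nonincreasing. Hence $\rho=0$.

Testing the equation for $\sigma$ with $\varphi_1(r-t+s)\varphi_2(r)$ gives $\int_{t-s}^\infty\sigma(t)\le\int_0^\infty\sigma(s)$. In particular $\sigma=0$ for $r>t$. Testing with $\varphi_1(r)$ then shows that $\int_0^\infty\sigma(t)$ is nondecreasing. Therefore
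\[
0\le\int_0^\infty\sigma(t)\,dr-\int_0^\infty\sigma(s)\,dr\le\int_0^{t-s}\sigma(t)\,dr .
\]
The Cauchy--Schwarz inequality gives continuity in time and \eqref{jbound}.
\end{proof}

\section{Energy near the axis}\label{sec_mor}
\subsection{A Morawetz estimate}
\begin{Lemma}\label{lem_mor}
Fix $\bar E,\delta>0$. Consider an approximate solution, a number $\lambda$ with $\eps<\lambda<1/(2\eps)$, and a time interval $I$ with $|I|\le\lambda$. Suppose that $\mu^t([0,2\lambda])\le E\le\bar E$ for $t\in I$. If $k\ge1$, suppose also that $|u|\le\pi-\delta$ on $I\times[\eps,2\lambda]$. Then
\begin{equation}\label{mor}
\frac1\lambda\int_I\mu^t([0,\theta\lambda])\,dt\le C\theta^\alpha E\qquad(0<\theta\le1)
\end{equation}
in each of the following cases:
\begin{itemize}
\item[(a)] $\alpha>0$ is small enough, depending on $\bar E$ and $\delta$;
\item[(b)] $\alpha\in(0,1)$ is arbitrary and $E$ is small enough, depending on $\alpha$.
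\end{itemize}
The constant $C$ depends only on $\alpha,\bar E,\delta$ and the equation.
\end{Lemma}
\begin{proof}
The equations and the inner boundary condition are scale invariant, and the outer boundary plays no role. So we take $\lambda=1$. Constants denoted by $C_0$ are independent of $\alpha$. Let $w=r^{-\alpha}\chi(r)$, where $\chi$ is a cutoff equal to $1$ on $[0,1]$ and supported in $[0,2)$. Write $\langle f\rangle=\int_I\int_\eps^1r^{-\alpha}f\,dr\,dt$ and
\begin{gather*}
\mathcal K=\langle ru_t^2\rangle,\qquad\mathcal W=\langle rc^2u_r^2\rangle,\qquad\mathcal V=\langle g^2/r\rangle,\\
\mathcal D=\big\langle\tfrac c4(\rho^2+\sigma^2)\big\rangle,\qquad\mathcal B=\eps^{-\alpha}\int_I\Gamma(u(t,\eps))\,dt .
\end{gather*}
It suffices to bound these five quantities by $CE$.

\step{1. The momentum identity.} Multiply \eqref{mom} by $rw$ and integrate. At $r=\eps$ we have $\frac{P+Q}4\ge\frac{g^2}{2r}$, so the boundary term can be dropped. Since $RS=r(u_t^2-c^2u_r^2)$, we obtain
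\begin{equation}\label{M1}
(2-\alpha)\mathcal K+2(1-\alpha)\mathcal D\le\alpha(\mathcal W-\mathcal V)+CE .
\end{equation}

\step{2. The Bogomolny quantity.} Set $Y=rcu_r-g$, so that $Y(t,\eps)=0$. From $Y^2/r=rc^2u_r^2+g^2/r-2\Gamma(u)_r$ and \eqref{Gam},
\[
\langle Y^2/r\rangle\ge\mathcal W+\mathcal V-2\alpha\langle\Gamma/r\rangle+2\mathcal B-2E .
\]
We claim that $\alpha\Gamma\le\frac34g^2$. This is trivial if $k=0$, so let $k\ge1$. In case (a), it follows from $\Gamma\le C_0g^2$ on $\{|u|\le\pi-\delta\}$. In case (b), \eqref{Gam} gives $|u|\le C\sqrt E$, and $\Gamma/g^2\to1/(2k)$ as $u\to0$. Thus
\begin{equation}\label{M2}
\mathcal W-\tfrac12\mathcal V+2\mathcal B\le\langle Y^2/r\rangle+2E .
\end{equation}

\step{3. A nonlocal multiplier.} Let $b=g'/c$, so that $b(0)=k$. Equation \eqref{wave} can be written as
\begin{equation}\label{Yeq}
\Big(\frac{ru_t}c\Big)_t=Y_r+\frac brY-\frac{c'}{c^2}\Big(ru_t^2+\frac c4(\rho^2+\sigma^2)\Big).
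\end{equation}
At each time, define
\[
\Phi(r)=-\int_r^2\mathcal G(r,y)w(y)Y(y)\frac{dy}y,\qquad\mathcal G(r,y)=\exp\Big(-\int_r^yb(u(z))\frac{dz}z\Big).
\]
Then $\Phi_r-b\Phi/r=wY/r$. On the range of $u$ we have $b\ge-C_0g^2$, and $\int g^2\,dz/z\le2E$. Hence $\mathcal G\le C_0$. Since $\int Y^2\,dy/y\le4E$,
\[
|\Phi|\le C_0\sqrt{E/\alpha}\;r^{-\alpha}.
\]
Multiply \eqref{Yeq} by $\Phi$ and integrate by parts. There is no boundary term in $r$, and those in $t$ are $O(E)$. With $\Theta=\Phi_t-wcu_t$, we get
\begin{equation}\label{M3}
\langle Y^2/r\rangle\le\mathcal K+C_0\sqrt{E/\alpha}\,(\mathcal K+\mathcal D)+\int_I\int_\eps^2\Theta\,\frac{ru_t}c\,dr\,dt+CE .
\end{equation}

\step{4. The term containing $\Theta$.} Differentiating the equation for $\Phi$ in time gives
\[
\Theta_r-\frac br\Theta=\Big(\frac{b'\Phi}r-w'c\Big)u_t,\qquad\Theta(2)=0 .
\]
Put $f=r^{1-\alpha/2}u_t$, and let $\|f\|$ be its norm in $L^2((\eps,2),dr/r)$. Then $\int_I\|f\|^2dt\le\mathcal K+2E$, and
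\begin{equation}\label{ker}
\int_\eps^2\Theta\,\frac{ru_t}c\,dr=\iint_{\eps<r<y<2}\mathcal H(r,y)\Big(\frac ry\Big)^{1+\alpha/2}f(r)f(y)\frac{dr}r\frac{dy}y,
\end{equation}
where
\[
\mathcal H(r,y)=\frac{\mathcal G(r,y)}{c(u(r))}\Big[y^{1+\alpha}w'(y)\,c(u(y))-y^\alpha\Phi(y)\,b'(u(y))\Big].
\]
We always have $|\mathcal H|\le C_0(1+\sqrt{E/\alpha})$. By Young's inequality in the variable $\log r$, \eqref{ker} is at most $C_0(1+\sqrt{E/\alpha})\|f\|^2$.

In case (b) we need a better bound. Now $b\ge0$, $|b-k|\le C\sqrt E$, and $|u(y)-u(r)|^2\le CE\log(y/r)$. For $y\le1$ it follows that
\[
\mathcal H(r,y)=-\alpha(r/y)^k+O\big(\sqrt E\,(1+\log(y/r))\big).
\]
The first term makes a nonpositive contribution to \eqref{ker}. Indeed, after symmetrization its kernel is a negative multiple of $e^{-(k+1+\alpha/2)|\log r-\log y|}$, and this exponential kernel is positive definite. The error contributes at most $C\sqrt E\|f\|^2$. The region $y>1$ contributes at most $C\sqrt E\|f\|$.

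\step{5. Conclusion.} By \eqref{M3} and Step 4,
\begin{equation}\label{M4}
\langle Y^2/r\rangle\le(1+\eta)\mathcal K+\eta\mathcal D+C\sqrt{E\mathcal K}+CE,
\end{equation}
where $\eta=C_0(1+\sqrt{\bar E/\alpha})$ in case (a), and $\eta=C\sqrt E$ in case (b). In both cases we can arrange that $\alpha\eta\le1-\alpha$. Combining \eqref{M1}, \eqref{M2} and \eqref{M4} yields
\[
(1-\alpha)(\mathcal K+\mathcal D)+\frac\alpha2\mathcal V+2\alpha\mathcal B\le C\sqrt{E\mathcal K}+CE .
\]
This bounds $\mathcal K,\mathcal D,\mathcal V,\mathcal B$ by $CE$. The bound on $\mathcal W$ follows from \eqref{M2} and \eqref{M4}.
\end{proof}

\subsection{Concentration times}
We return to the sequence $u_n$ and its limit. If $k=0$, set $T_1=\infty$. If $k\ge1$, let $T_1$ be the supremum of those $T$ for which there is $\delta>0$ such that
\[
|u_n|\le\pi-\delta\quad\text{on }[0,T]\times[\eps_n,\delta]\quad\text{for all large }n .
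\]
For each $T<T_1$, Lemma \ref{lem_mor} applies on $[0,T]$ at all small scales, with uniform constants.

\begin{Lemma}\label{lem_count}
We have $T_1>0$, and $M(T_1)\ge E_*$ if $T_1<\infty$. The set of $t<T_1$ with $M(t)>0$ is countable.
\end{Lemma}
\begin{proof}
Let $k\ge1$ and $M(t)<E_*$. By \eqref{speed} and \eqref{Gam}, there is $\delta>0$ such that $\Gamma(u_n)\le E_*-\delta$ in a fixed neighborhood of $(t,0)$, for all large $n$. In that neighborhood $u_n$ stays at a fixed distance from $\pm\pi$. Since $M(0)=0$ and $u_n(0,\eps_n)=0$, the first two assertions follow by continuity.

Now let $k\ge0$ and $0\le s<t\le T<T_1$, with $\lambda=t-s$ small. Put $\bar e(r)=\int_s^te_n(t',r)\,dt'$. The right-hand side of \eqref{mom} and $(g^2/r)_r$ are both $O(e_n/r)$. Hence
\[
|\bar e'(r)|\le\frac Cr\,\bar e(r)+C\big(e_n(s,r)+e_n(t,r)\big).
\]
By \eqref{speed}, there is $r'\in[2\lambda,3\lambda]$ with $\bar e(r')\le\mu_n^s([\lambda,4\lambda])$. Gronwall's inequality in $r$ then gives, for $0<\theta<1$,
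\[
\bar e(r)\le C_\theta(\mu_n^s+\mu_n^t)([\theta\lambda,4\lambda])\qquad\text{for }\theta\lambda\le r\le2\lambda .
\]
On the other hand, $\mu_n^s([0,\lambda])\le\lambda^{-1}\int_s^t\mu_n^{t'}([0,2\lambda])\,dt'$. We estimate the part $r\le\theta\lambda$ of this integral by Lemma \ref{lem_mor}(a), and let $n\to\infty$. The result is
\begin{equation}\label{side}
M(s)\le C\theta^\alpha+C_\theta(\mu^s+\mu^t)\big((0,4\lambda]\big).
\end{equation}

Suppose that $t_i\to t_*$ in $[0,T]$, with $t_i\ne t_*$ and $M(t_i)\to M(t_*)>0$. Let $\lambda_i=|t_i-t_*|$. Then $\mu^{t_*}((0,4\lambda_i])\to0$, and
\[
\mu^{t_i}\big((0,4\lambda_i]\big)\le\mu^{t_*}([0,5\lambda_i])-M(t_i)\to0 .
\]
So \eqref{side} gives $M(t_*)\le C\theta^\alpha$ for every $\theta$, a contradiction. Thus every point of the set $\{(t,M(t)):t\le T,\ M(t)>0\}\subset\R^2$ is isolated, and the set is countable.
\end{proof}

\begin{Lemma}\label{lem_pow}
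For $j$-a.e.\ $t<T_1$, we have $\mu^t([0,\lambda])=O(\lambda^{7/8})$ as $\lambda\to0$.
\end{Lemma}
\begin{proof}
Since $j$ has no atoms, $M(t)=0$ for $j$-a.e.\ $t<T_1$. By \eqref{speed}, each such time has a neighborhood $I$ on which Lemma \ref{lem_mor}(b) applies, at some fixed scale, with $\alpha=31/32$. Countably many of these intervals cover all such times. On each of them,
\[
\int_I\mu^t([0,\lambda])\,dt\le C\lambda^{31/32}.
\]
Divide $I$ into intervals $I'$ of length $\lambda=2^{-m}|I|$, and put $E_{I'}=\sup_{t\in I'}\mu^t([0,\lambda])$. By \eqref{speed}, $E_{I'}\le\inf_{t\in I'}\mu^t([0,2\lambda])$. Hence $\sum E_{I'}\le C\lambda^{-1/32}$.

If $E_{I'}>\lambda^{7/8}$, then \eqref{jbound} gives $j(I')\le C\sqrt{\lambda E_{I'}}\le C\lambda^{1/16}E_{I'}$. The union of these intervals has $j$-measure at most $C\lambda^{1/32}$, which is summable in $m$. The Borel--Cantelli lemma completes the proof.
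\end{proof}

\section{No oscillations are emitted by the axis}\label{sec_emit}
This section proves the following proposition.

\begin{Proposition}\label{prop_j}
The measure $j$ vanishes on $[0,T_1)$.
\end{Proposition}

\subsection{Tubes of incoming characteristics}
Fix $T<T_1$. For $\xi\le T$, let $X_n(t,\xi)$ be the incoming characteristic which reaches the boundary at time $\xi$:
\[
\partial_tX_n=-c\big(u_n(t,X_n)\big),\qquad X_n(\xi,\xi)=\eps_n,\qquad0\le t\le\xi .
\]
Given $t_0\in(0,T)$ and a small $\lambda>0$, write
\[
I_\lambda=[t_0-\lambda,t_0+\lambda],\qquad j_\lambda=j(I_\lambda),\qquad\Lambda_n(t,\lambda)=X_n(t,I_\lambda).
\]
Thus $\Lambda=\Lambda_n(t,\lambda)$ is the section at time $t$ of the tube arriving during $I_\lambda$. We measure the oscillation of the incoming wave on it by
\begin{equation}\label{Delta}
\begin{split}
\Delta_n(t,\lambda)&=|\Lambda|\int_\Lambda P_n\,dr-\Big(\int_\Lambda R_n\,dr\Big)^2\\
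&=|\Lambda|\min_{\beta\in\R}\int_\Lambda\big((R_n-\beta)^2+c\rho_n^2\big)\,dr .
\end{split}
\end{equation}
The second form shows that this expression does not decrease when $\Lambda$ is enlarged.

\begin{Lemma}\label{lem_good}
Along a subsequence, $j$-a.e.\ $t_0\in(0,T)$ has the following properties as $\lambda\to0$. First,
\begin{equation}\label{g1}
\mu^{t_0}([0,\lambda])=O(\lambda^{7/8}),\qquad\lambda=O(j_\lambda).
\end{equation}
Second, for every rational $s\in(0,t_0)$,
\begin{equation}\label{g2}
\limsup_{n}\int_{\Lambda_n(s,\lambda)}(1+P_n(s))\,dr=O(j_\lambda),\qquad\limsup_n\Delta_n(s,\lambda)=o(j_\lambda^2).
\end{equation}
\end{Lemma}
\begin{proof}
For any Radon measure $\nu$, the ratio $\nu(I_\lambda)/j_\lambda$ has a finite limit $d\nu/dj$ at $j$-a.e.\ $t_0$. Applied to Lebesgue measure, together with Lemma \ref{lem_pow}, this gives \eqref{g1}.

By a diagonal argument we may assume two convergences for each rational $s$. The increasing functions $X_n(s,\cdot)$ converge pointwise to a function $X>0$ on $(s,T)$. The pullbacks of $(1+P_n(s))\,dr$ by $X_n(s,\cdot)$ converge weakly. Differentiating the latter limit with respect to $j$ gives the first part of \eqref{g2}.

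Let $\Lambda=[X((t_0-\lambda)-),X((t_0+\lambda)+)]$, so that $|\Lambda|=dX(I_\lambda)$. Every neighborhood of $\Lambda$ contains $\Lambda_n(s,\lambda)$ for large $n$. If $dX/dj=0$ at $t_0$, then $|\Lambda|=o(j_\lambda)$, and the second part of \eqref{g2} follows from the first.

It remains to consider points with $0<dX/dj<\infty$. Since $\rho(s)=0$, every $r>0$ outside a Lebesgue null set $\mathcal Z$ has the following property: as intervals containing $r$ shrink, the averages of $R(s)$ and $\mu_-^s$ tend to $R(s,r)$ and $R(s,r)^2$. The continuity points of $X$ which are mapped into $\mathcal Z$ form a $dX$-null set. Also $(dX/dj)\,j\le dX$, and $j$ has no atoms. So for $j$-a.e.\ $t_0$ under consideration, $X$ is continuous at $t_0$ and $X(t_0)\notin\mathcal Z$. By the monotonicity of \eqref{Delta},
\[
\limsup_n\Delta_n(s,\lambda)\le|\Lambda|\,\mu_-^s(\Lambda)-\Big(\int_\Lambda R(s)\,dr\Big)^2=o(|\Lambda|^2)=o(j_\lambda^2).\qedhere
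\]
\end{proof}

Suppose that $j((0,T))>0$, and fix a time $t_0$ as in Lemma \ref{lem_good}. From now on constants may depend on $t_0$. Define
\[
\mathcal N(\lambda)=\sup_{\ell\ge\lambda}\frac{\mu^{t_0}([0,\ell])}{\ell}\le C\lambda^{-1/8}.
\]
By \eqref{jbound} and \eqref{speed},
\begin{equation}\label{jN}
j_\lambda^2\le C\lambda\,\mu^{t_0}([0,3\lambda])\le C\lambda^2\mathcal N(\lambda)\le C\lambda^{15/8}.
\end{equation}
The next lemma carries the information in \eqref{g2} from a fixed time to distances of order $\lambda$ from the axis.

\begin{Lemma}\label{lem_tube}
There is a constant $C$ such that, for every $K\ge2$,
\[
\limsup_{\lambda\to0}\ \limsup_{n\to\infty}\ \frac{\Delta_n(t_0-K\lambda,\lambda)}{\lambda^2\mathcal N(\lambda)}\le\frac CK .
\]
\end{Lemma}
\begin{proof}
Fix a rational $s_0<t_0$ close to $t_0$. We take $\lambda$ small, then $n$ large, and omit the index $n$. Consider $\xi\in I_\lambda$ and $s_0\le t\le t_0-2\lambda$, and put $\tau=t_0-t$. In this part of the tube, $c_0\tau/2\le r\le2\tau$.

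\step{1. The size of $u$.} Weak convergence, used at finitely many dyadic radii, and the bound on the total energy show that the approximate solution satisfies
\begin{equation}\label{om}
\Psi(t_0,\ell)\le C\omega(\ell),\qquad\omega(\ell):=\min\{\ell^{7/8},\mathcal N(\lambda)\ell\},\qquad\ell\ge\lambda .
\end{equation}
Set $u_*=0$ if $k\ge1$, and $u_*=u(t_0,\lambda)$ if $k=0$. Then, in the tube,
\begin{equation}\label{usize}
|u-u_*|\le C\sqrt{\omega(\tau)} .
\end{equation}
For $k\ge1$, this follows from \eqref{speed}, \eqref{Gam} and $|u|<\pi$. For $k=0$, \eqref{speed} and \eqref{hol} bound the oscillation of $u$ on $\{|t-t_0|\le\ell,\ c_0\ell/2\le r\le2\ell\}$ by $C\sqrt{\omega(\ell)}$. We sum these bounds over dyadic $\ell$ between $\lambda$ and $\tau$.

\step{2. Removing the geometric source.} A dot denotes the time derivative at fixed $\xi$. Define $A(t,\xi)$ by $\dot A=h_-$ and $A(s_0,\xi)=0$. The function $U=\int_{u_*}^uc(s)\,ds$ satisfies $\dot U=cS/\sqrt r$. Hence
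\begin{equation}\label{A}
A(t,\xi)=\Big[\frac U{2\sqrt r}\Big]_{s_0}^t+\int_{s_0}^t\frac{gg'-cU/4}{r^{3/2}}\,dt' ,
\end{equation}
and \eqref{usize} gives $|A|\le C\tau^{-1/16}$.

Let $m=\partial_\xi X>0$, so that $\dot m=-c_rm$, and put
\[
z=(z_1,z_2,z_3)=m\,\big(1,\ R+A,\ P+2AR+A^2\big).
\]
When we differentiate using \eqref{bal}, the terms containing $h_-$ cancel:
\begin{align*}
\dot z_1&=-2am(R-S),\\
\dot z_2&=-am\big[P+Q-2RS+2A(R-S)\big],\\
\dot z_3&=2am\big[SP-RQ-A(P+Q-2RS)-A^2(R-S)\big].
\end{align*}
Since $|a|\le Cr^{-1/2}$ and $m(1+P)\le C(1+A^2)|z|$,
\[
|\dot z|\le C\tau^{-1/2}(1+A^2)^2(1+Q)|z|\le C\tau^{-3/4}(1+Q)|z| .
\]
By \eqref{flux}, \eqref{speed} and \eqref{om}, the integral of $Q$ along the characteristic after time $t$ is at most $C\tau^{7/8}$. Summing over dyadic intervals and applying Gronwall's inequality, we obtain
\[
|z(t)|\le C|z(s_0)|,\qquad|z(t')-z(t)|\le C\tau^{1/8}|z(s_0)|\qquad(t\le t'\le t_0-2\lambda).
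\]
Let $Z(t)=\int_{I_\lambda}z\,d\xi$. By the first part of \eqref{g2} at time $s_0$,
\begin{equation}\label{Z}
|Z(t)|\le Cj_\lambda,\qquad|Z(t')-Z(t)|\le C\tau^{1/8}j_\lambda .
\end{equation}

\step{3. The oscillation of $A$ across the tube.} The width of the tube is $d(t)=Z_1(t)$. It satisfies $d(t)\le2\tau$, so $d(t_0-2\lambda)\le4\lambda$. By \eqref{Z} and \eqref{jN},
\begin{equation}\label{width}
d(t)\le C\big(\lambda+\lambda^{15/16}\tau^{1/8}\big).
\end{equation}
Write $\mathcal N=\mathcal N(\lambda)$. On the section at time $t$, the Cauchy--Schwarz inequality gives $\osc u\le C\sqrt{\mathcal Nd}$. Also $|U|+|g|\le C\min\{1,\sqrt{\mathcal N\tau}\}$. Therefore
\[
\osc\frac U{\sqrt r}+\tau\osc\frac{gg'-cU/4}{r^{3/2}}\le C\sqrt{\mathcal Nd/\tau}.
\]
Inserting \eqref{width} and integrating in \eqref{A}, we find
\begin{equation}\label{oscA}
\osc_{\xi\in I_\lambda}A(t,\xi)\le C\sqrt{\mathcal N}\,\big(\lambda^{1/2}\tau^{-1/2}+\lambda^{15/32}\tau^{-7/16}\big).
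\end{equation}

\step{4. Conclusion.} The quantity $\widetilde\Delta(t)=Z_1Z_3-Z_2^2$ is the second expression in \eqref{Delta} with $R+A$ in place of $R$. By the triangle inequality,
\begin{equation}\label{tri}
\Big|\sqrt{\Delta(t,\lambda)}-\sqrt{\widetilde\Delta(t)}\,\Big|\le d(t)\osc A(t,\cdot).
\end{equation}
Below, $o(\cdot)$ refers to $n\to\infty$ followed by $\lambda\to0$. Fix a rational $s\in(s_0,t_0)$. Then $d(s)\le Cj_\lambda$, and $\osc A(s,\cdot)=o(1)$ by \eqref{oscA} and $\mathcal N\le C\lambda^{-1/8}$. So \eqref{g2} and \eqref{tri} give $\widetilde\Delta(s)=o(j_\lambda^2)$. By \eqref{Z},
\[
\widetilde\Delta(t_0-K\lambda)\le o(j_\lambda^2)+C(t_0-s)^{1/8}j_\lambda^2,
\]
with $C$ independent of $s$. Letting $s\to t_0$ and using \eqref{jN}, we get $\widetilde\Delta(t_0-K\lambda)=o(\lambda^2\mathcal N)$.

At $t=t_0-K\lambda$, for small $\lambda$, \eqref{width} and \eqref{oscA} give
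\[
d(t)\osc A(t,\cdot)\le C\lambda\sqrt{\mathcal N}\,\big(K^{-1/2}+\lambda^{1/32}\big).
\]
A second use of \eqref{tri} proves the lemma.
\end{proof}

\subsection{A Liouville lemma}
\begin{Lemma}\label{lem_liou}
Let $v$ be a continuous weak solution of $v_{tt}=v_{rr}+v_r/r-k^2v/r^2$ on $\R\times(0,\infty)$, with $(v_t,v_r)$ weakly continuous in time in $L^2_{loc}$. Assume that
\begin{gather}
\int_0^\ell\Big(v_t^2+v_r^2+\frac{k^2v^2}{r^2}\Big)r\,dr\le C(1+\ell+|t|)\qquad(\ell>0,\ t\in\R),\label{L1}\\
\min_{\beta\in\R}\int_{K-L}^{K+L}\big|\sqrt r\,(v_t+v_r)(-K,r)-\beta\big|^2dr\le\frac{CL^2}K\label{L2}
\end{gather}
for all integers $K,L$ with $1\le L\le K/2$. Then $v$ is constant, and $v=0$ if $k\ge1$.
\end{Lemma}
\begin{proof}
The function $V=ve^{ik\vartheta}$ has locally finite energy. It solves the free wave equation in all of $\R^{1+2}$, because a point has zero capacity in $\R^2$. For $\psi\in C_c^\infty(0,\infty)$, put
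\[
\phi(t,r)=\int_0^\infty\psi(\zeta)e^{i\zeta t}J_k(\zeta r)\,d\zeta ,
\]
where $J_k$ is the Bessel function. Then $\phi e^{-ik\vartheta}$ is a free wave with Schwartz data. Consequently
\[
\mathcal I=\int_0^\infty\Big(v_t\phi_t+v_r\phi_r+\frac{k^2v\phi}{r^2}\Big)r\,dr
\]
is independent of time. We evaluate it at $t=-K$ as $K\to\infty$.

Hankel's expansion gives $\sqrt xJ_k(x)=e^{ix}q(x)+e^{-ix}\overline{q(x)}$, where $|\partial_x^l(q-q_0)|\le C_lx^{-1-l}$ for $x\ge1$ and $q_0$ is a constant. Set
\[
f(y)=iq_0\int_0^\infty\psi(\zeta)\sqrt\zeta\,e^{i\zeta y}\,d\zeta .
\]
This is a Schwartz function with mean zero. Integration by parts in $\zeta$ gives, at $t=-K$ and for every $l$,
\[
|\sqrt r\,\phi_t-f(r-K)|+|\sqrt r\,\phi_r-f(r-K)|+\frac{k|\phi|}{\sqrt r}\le\frac{C_l}{K(1+|r-K|)^l}.
\]
For $r\ge K/2$ this uses the expansion. For $r\le K/2$, all terms decay faster than any power of $K$, by Bessel's integral formula and nonstationary phase. With \eqref{L1} we obtain
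\[
\mathcal I=\int_0^\infty\sqrt r\,(v_t+v_r)(-K,r)f(r-K)\,dr+O(K^{-1/2}).
\]
Take $L=\lfloor K^{1/4}\rfloor$. The minimizer in \eqref{L2} satisfies $|\beta|\le C\sqrt K$ by \eqref{L1}. Since $f$ decays rapidly and has mean zero, we may restrict the integral to $|r-K|\le L$ and subtract $\beta$ from $\sqrt r(v_t+v_r)$, with an error tending to zero. By \eqref{L2}, what remains is $O(K^{-1/4})$. Hence $\mathcal I=0$.

Given $t$, choose $\psi=\psi_0e^{-i\zeta t}$ with $\psi_0$ real, and take the imaginary part of $\mathcal I$ at time $t$. This gives
\[
\int_0^\infty v_t(t,r)\int_0^\infty\psi_0(\zeta)J_k(\zeta r)\,\zeta\,d\zeta\ r\,dr=0 .
\]
So the spatial Fourier transform of $V_t(t)$ is supported at the origin, and $V_t(t)$ is a polynomial. By \eqref{L1} it vanishes. Thus $V$ is harmonic. The mean value property and \eqref{L1} now give $\nabla V=0$.
\end{proof}

\subsection{Proof of Proposition \ref{prop_j}}
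We derive a contradiction at the time $t_0$ fixed above.

\step{1. Choice of scales.} By \eqref{g1} and \eqref{jN}, the ratio $\mu^{t_0}([0,\lambda])/\lambda$ is bounded below by a positive constant as $\lambda\to0$. We can therefore choose $\lambda_i\to0$ such that
\[
\eta_i^2:=\mu^{t_0}([0,\lambda_i])\ge C^{-1}\lambda_i\,\mathcal N(\lambda_i).
\]
Indeed, if $\mathcal N$ is bounded, any sequence will do. Otherwise, take $\lambda_i\ge1/i$ at which the ratio is at least $\frac12\mathcal N(1/i)$. By \eqref{g1}, $\eta_i\to0$.

For indices $n_i$ to be chosen, and with $u_*$ as in Lemma \ref{lem_tube} for $\lambda=\lambda_i$, set
\[
v_i(t,r)=\frac{u_{n_i}(t_0+\lambda_it,\lambda_ir)-u_*}{\eta_i},\qquad\hat\mu_i^t(B)=\eta_i^{-2}\mu_{n_i}^{t_0+\lambda_it}(\lambda_iB).
\]
Rescale $R,S,\rho,\sigma$ with the factor $\sqrt{\lambda_i}/\eta_i$, and $P,Q$ with its square, and mark the results by hats. By \eqref{om}, \eqref{speed} and Lemma \ref{lem_tube}, a diagonal choice of $n_i$ gives $\eps_{n_i}/\lambda_i\to0$ and
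\begin{gather}
\hat\mu_i^t([0,\ell])\le C(1+\ell+|t|),\qquad\hat\mu_i^0([0,2])\ge\tfrac12,\label{B1}\\
\limsup_{i\to\infty}\frac{\Delta_{n_i}(t_0-K\lambda_i,L\lambda_i)}{\lambda_i\eta_i^2}\le\frac{CL^3}K\qquad\text{for all integers }1\le L\le K/2 .\label{B2}
\end{gather}
The quotient in \eqref{B2} is the expression \eqref{Delta} for the rescaled functions at time $-K$.

\step{2. The limit wave vanishes.} By \eqref{usize} and \eqref{hol}, along a subsequence $v_i\to v$ locally uniformly on $\R\times(0,\infty)$. Since $\eta_i\to0$, we may assume that the rescaled wave speeds converge locally uniformly to a constant $c_*$. Equation \eqref{wave} becomes
\begin{equation}\label{vi}
(rv_{i,t})_t-(rc^2v_{i,r})_r+\frac{gg'}{\eta_ir}=O(\eta_i)\quad\text{in }L^\infty_{t,loc}L^1_{r,loc}.
\end{equation}
Hence $v_{tt}=c_*^2(v_{rr}+v_r/r-k^2v/r^2)$, and $\hat R_i(t)\wto\sqrt r\,(v_t+c_*v_r)(t)$ for every $t$.

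All speeds lie in $[c_0,1]$, so the rescaled characteristics converge to straight lines, up to the axis. The sections in \eqref{B2} therefore converge to $\Lambda_{K,L}=[c_*(K-L),c_*(K+L)]$. By \eqref{B1}, \eqref{B2} and lower semicontinuity, the function $v(t,c_*r)$ satisfies the hypotheses of Lemma \ref{lem_liou}. Since $v(0,1)=0$ when $k=0$, we conclude that $v=0$ in all cases.

\step{3. The limit energy vanishes.} Multiply \eqref{vi} by $v_i$ times a test function. Since $v_i\to0$ locally uniformly, we get $\hat R_i\hat S_i\wto0$ in $r>0$. The rescaled potential energy also tends to zero locally. By \eqref{en} and \eqref{mom}, along a subsequence $\hat P_i(t)\,dr$ and $\hat Q_i(t)\,dr$ converge for every $t$ to weakly continuous measures $\nu_-^t$ and $\nu_+^t$ on $(0,\infty)$. Passing to the limit in those two identities gives
\[
(\partial_t-c_*\partial_r)\nu_-=0,\qquad(\partial_t+c_*\partial_r)\nu_+=0\qquad\text{in }r>0 .
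\]

Since $\hat R_i(-K)\wto0$, \eqref{B2} shows that $\nu_-^{-K}$ gives mass at most $CL^2/K$ to the interior of $\Lambda_{K,L}$. Any compact radial interval at a fixed time is transported backward into this interior, for one fixed $L$ and all large $K$. Letting $K\to\infty$ gives $\nu_-=0$.

Finally, the measures $\hat\mu_i^t$ converge along a subsequence, for every $t$, to a weakly continuous family $\hat\mu^t$ on $[0,\infty)$. Lemma \ref{lem_mor}(a), applied with $\lambda=2L\lambda_i$ and $E=CL\eta_i^2$, gives
\[
\int_{-L}^L\hat\mu_i^t([0,\theta])\,dt\le C_L\theta^\alpha .
\]
So the space-time limits of the energy and its flux give no mass to the axis. These limits are therefore $\nu_+/4$ and $c_*\nu_+/4$. The energy identity holds on the whole line, and we obtain
\[
(\partial_t+c_*\partial_r)\hat\mu=0\qquad\text{on }\R\times\R .
\]
Thus $\hat\mu^0$ is the translate of $\hat\mu^{-K}$ by $c_*K$. It is supported in $[c_*K,\infty)$ for every $K$, so it vanishes. This contradicts \eqref{B1} and proves Proposition \ref{prop_j}.\qed

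\section{Proofs of the main theorems}\label{sec_end}
\subsection{The solution up to time $T_1$}
By Propositions \ref{prop_def} and \ref{prop_j}, we have $P=R^2$ and $Q=S^2$ at every finite time $t\le T_1$. Proposition \ref{prop_lim} then gives the properties of $\mu_\pm$ in Definition \ref{def_con}, apart from any singular part prescribed initially. It also gives \eqref{wave} with $\rho=\sigma=0$ in $r>0$. The regularity in Definition \ref{def_weak} follows from \eqref{hol} and Proposition \ref{prop_lim}.

To obtain \eqref{weak} up to the axis, multiply $\varphi$ by cutoffs $\chi_m(r)\in[0,1]$ which vanish near $0$, tend to $1$, and satisfy $\int|\chi_m'|^2r\,dr\to0$. The additional term tends to zero because $u_r\in L_t^\infty L^2(r\,dr)$. The other terms converge by dominated convergence.

By Lemma \ref{lem_count}, $M$ vanishes on $[0,T_1)$ outside a countable set. The limit of the energy flux is dominated by $\mu^t\,dt$, so it gives no mass to the axis and equals $\frac c4(\mu_+-\mu_-)$. Hence the solution is conservative across the axis on $[0,T_1)$, with energy $E_0$.

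\subsection{Proof of Theorem \ref{thm0}}
For $k=0$ we have $T_1=\infty$, so the solution is global and conservative. Estimate \eqref{decay} follows from Lemma \ref{lem_mor}(a), with $I=[0,T]$ and $\lambda=T$, by letting $n\to\infty$.\qed

\subsection{Proof of Theorem \ref{thm1}}
Suppose that $T_1<\infty$. The functions $(u,u_t)(T_1)$ and the measures $\mu_\pm^{T_1}$ are data of the type allowed in Section \ref{sec_comp}. By Lemma \ref{lem_count}, their energy is
\[
E_1=E_0-M(T_1)\le E_0-E_* .
\]
Equation \eqref{eq} is invariant under $u\mapsto u+\pi$, so we can repeat the construction from these data. The quantities $u,R,S,\mu_\pm$ are weakly continuous at $T_1$ in $r>0$. Hence the equation and the balance laws hold across that time. After at most $E_0/E_*$ restarts, the solution is global. This proves (i).

For (ii), normalize $u_0(0)=u_0(\infty)=0$ and fix $T$. By \eqref{speed} and \eqref{hol},
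\[
\lim_{\ell\to\infty}\ \limsup_{n\to\infty}\ \sup_{t\le T}|u_n(t,\ell)|=0 .
\]
Choose $\ell\ge2T$ large, and then $n$ large. Adding \eqref{Gam} to the integral of $|\Gamma(u_n)_r|\le e_n$ over $[r,\ell]$, we obtain
\[
2\Gamma(u_n(t,r))\le\mu_n^t([0,\ell])+\Gamma(u_n(t,\ell))\le E_*+\tfrac12E_0<2E_*
\]
for $t\le T$ and $r\le\ell$. By continuity, $|u_n|\le\pi-\delta$ on $[0,T]\times[\eps_n,2T]$, where $\delta>0$ depends only on $E_0$ and the equation. Thus $T_1=\infty$, and Lemma \ref{lem_mor}(a) gives \eqref{decay} as before.\qed

\end{document}
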